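# Scheduling Backwards: A 2.684-Approximation for Weighted Completion Time with Precedence Constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider nonpreemptive scheduling of precedence-constrained jobs on identical machines to minimise total weighted completion time. The best known approximation factors are $2+2\ln 2+\varepsilon\approx3.387$, due to Li, and $4$ when precedence constraints carry delays, due to Munier, Queyranne, and Schulz. We give a deterministic polynomial-time $2.684$-approximation that allows both release dates and delays. The guarantee holds against the preemptive optimum, so it also improves the factor $3$ for preemptive scheduling. For unit jobs without delays, we lower Li's factor $1+\sqrt2$ to $2.31$. We also show that the time-indexed relaxation has integrality gap at least $57/28>2$ for unit jobs. Under a hypothesis of Bazzi and Norouzi-Fard, no polynomial-time algorithm achieves a factor below $57/28$ unless $\mathrm P=\mathrm{NP}$.

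**Keywords.** Weighted completion time, precedence constraints, approximation algorithms, list scheduling, integrality gaps.

## 1 Introduction

When dependent jobs share a pool of machines, some of their results are usually more urgent than others. A scheduler that keeps every machine busy may start a long job just before an urgent one becomes ready. Without preemption, that decision cannot be undone. Keeping machines free avoids this risk but delays all the work that could have used them. A good schedule has to limit both losses for all jobs at once.

We work in the model of Munier, Queyranne, and Schulz [MQS98, QS06].

**Definition 1 (Weighted Completion Time with Precedence Delays).** The input is a number $m$ of identical machines and a directed acyclic graph $(J,E)$ on $n$ jobs. Job $j$ has a processing time $p_j\ge1$, a release date $r_j\ge0$, and a weight $w_j\ge0$. Arc $(i,j)$ has a delay $d_{ij}\ge0$. All these numbers are integers in binary. Put $\ell_{ij}=p_i+d_{ij}$.

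A *timetable* is a vector $a\in\mathbb R^J$ of start times with $a_j\ge r_j$ for all jobs and $a_j\ge a_i+\ell_{ij}$ for all arcs. A *schedule* is a timetable $S$ such that no time lies in more than $m$ of the intervals $[S_j,S_j+p_j)$. We seek a schedule of minimum cost $\sum_jw_jC_j$, where $C_j=S_j+p_j$.

The intervals of a schedule can be assigned to machines greedily. Without release dates and delays, this is the problem $P|\mathrm{prec}|\sum w_jC_j$. In a *preemptive* schedule, a job may be interrupted and resumed on any machine. We write $\mathrm{OPT}$ for the minimum cost of a schedule and $\mathrm{OPT}_{\rm p}\le\mathrm{OPT}$ for the infimum over preemptive schedules.

**Our Results.** The main result brings the approximation factor below three in the full model.

**Theorem 2.** *A deterministic polynomial-time algorithm computes a nonpreemptive schedule of cost at most $2.684\,\mathrm{OPT}_{\rm p}$.*

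**Theorem 3.** *For unit processing times, zero delays, and arbitrary release dates, there is a deterministic polynomial-time $\rho_1$-approximation, where*
$$\rho_1=2+\frac1{6-4\ln2}<2.31 .$$

The time-indexed LP in the next theorem is defined in Section 2. The $k$-partite hypothesis of Bazzi and Norouzi-Fard [BN15] is stated in Appendix B.

**Theorem 4.**

*(a) For unit jobs without release dates or delays, the time-indexed LP has integrality gap at least $57/28$. Under the $k$-partite hypothesis, this case is NP-hard to approximate within any constant below $57/28$.*

*(b) In the full model, the integrality gap of the time-indexed LP lies between $(3+\sqrt5)/2=2.618\ldots$ and $2.684$.*

Only the hardness statement is conditional. We do not determine the exact approximation threshold, which remains open.

The algorithm of Theorem 2 extracts a family of timetables from one LP solution. It turns each into a schedule by placing the jobs from last to first, and it keeps the cheapest result.

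For the makespan objective, Graham's list scheduling [Gra66] achieves factor $2$. For weighted completion time, Hall, Schulz, Shmoys, and Wein [HSSW97] obtained factor $7$, and factor $3$ with preemption. Jäger and Warode [JW23] matched the latter with a strongly polynomial algorithm for instances without release dates. Munier, Queyranne, and Schulz [MQS98, QS06] reached factor $4$ for Definition 1 by list scheduling in the order of LP midpoints. Improving this factor became a well-known question; see the discussion after Open Problem 9 in [SW99]. For zero delays, Li [Li20] obtained $2+2\ln2+\varepsilon$ in general and $1+\sqrt2$ for unit jobs.

| Problem | Best previous factor known to us | This paper |
|---|---|---|
| Nonpreemptive, with delays | $4$ [MQS98] | $2.684$ |
| Nonpreemptive, zero delays | $3.387$ [Li20] | $2.684$ |
| Preemptive, zero delays | $3$ [HSSW97] | $2.684$ |
| Unit jobs, zero delays | $2.415$ [Li20] | $2.31$ |

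Under a variant of the Unique Games Conjecture, factor $2$ is optimal for two special cases of $P|\mathrm{prec}|\sum w_jC_j$: a single machine [BK09] and the makespan [Sve11]. Li [Li20] notes that no stronger hardness was known for the general problem. Theorem 4(a) shows that, under the $k$-partite hypothesis, the general problem is strictly harder to approximate than both.

**Origin of the Techniques.** Our starting point is the analysis of Jansen and Ohnesorge [JO26] for the makespan of moldable jobs. They round one LP solution with a family of parameter pairs and bound work only on average over this family. They use one set of weights for work and another for the schedules. We apply this scheme to the work that precedes each individual job, with a compression factor in place of their processor cap.

Our thresholds are the classical $\alpha$-points [PSW98, HSSW97]. Averaging over them goes back to [Goe97, CMNS01], and Li [Li20] uses them for unit jobs. To handle arbitrary processing times, we run a job-driven list rule like that of [MQS98] backwards in time and preserve the gaps between completion times. Lemma 6 shows that a job then waits only for work that precedes its completion in the timetable.

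**Organisation.** Section 2 describes the relaxation and the algorithm. Section 3 analyses it for general parameters, Section 4 fixes the parameters, and Section 5 proves Theorem 2. Appendix A treats unit jobs, and Appendix B proves Theorem 4.

## 2 The Algorithm

Number the jobs $1,\dots,n$ so that $i<j$ for every arc $(i,j)$. Write $(z)_+=\max\{z,0\}$. The work that a timetable $a$ places before time $t$ is
$$V_a(t)=\sum_{k\in J}\min\{p_k,(t-a_k)_+\}.$$
This quantity is nondecreasing in $t$ and nonincreasing in each $a_k$.

As in [HSSW97], a geometric grid keeps the LP small. Put
$$H=\max_jr_j+\sum_jp_j+\sum_{(i,j)\in E}d_{ij},\qquad \eta=\frac1{10^5(n+1)}.$$
Let $\mathcal T$ consist of $\eta,\ \eta(1+\eta),\ \eta(1+\eta)^2,\dots$, up to the first value that is at least $H$. Then $|\mathcal T|=O(n\log(2nH))$.

For $\tau\in\mathcal T$, the variable $x_{j\tau}\ge0$ is the fraction of job $j$ started at time $\tau$. We fix $x_{j\tau}=0$ for $\tau<r_j$. The LP minimises $\sum_{j,\tau}w_j(\tau+p_j)x_{j\tau}$ subject to
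$$\sum_\tau x_{j\tau}=1\qquad(j\in J),\tag{2.1}$$
$$\sum_{\tau\le t}x_{j\tau}\le\sum_{\tau:\ \tau+\ell_{ij}\le(1+\eta)t}x_{i\tau}\qquad((i,j)\in E,\ t\in\mathcal T),\tag{2.2}$$
$$\sum_{k,\tau}x_{k\tau}\min\{p_k,(t-\tau)_+\}\le mt\qquad(t\ge0).\tag{2.3}$$
The left side of (2.3) is piecewise linear in $t$, zero at $t=0$, and eventually constant. It therefore suffices to impose (2.3) at the breakpoints $\tau$ and $\tau+p_k$, of which there are polynomially many.

The standard *time-indexed LP*, as in [Li20], uses $\mathcal T=\{0,\dots,H\}$ and $\eta=0$. It replaces (2.3) by the stronger constraints
$$\sum_k\ \sum_{\tau:\ \tau\le t<\tau+p_k}x_{k\tau}\le m\qquad(t\in\mathbb Z_{\ge0}).\tag{2.4}$$
We need this version only in the appendices.

### 2.1 Rounding, Compression, and Backward List Scheduling

Fix an optimal solution $x$ of (2.1)–(2.3). For a *threshold* $\alpha\in(0,1]$, define
$$q_j(\alpha)=\min\Big\{t\in\mathcal T:\sum_{\tau\le t}x_{j\tau}\ge\alpha\Big\},\qquad a_j(\alpha)=(1+\eta)^jq_j(\alpha).$$
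The factor $(1+\eta)^j$ compensates for the slack in (2.2). Let $\mathcal A$ be the set of all positive partial sums $\sum_{\tau\le t}x_{j\tau}$. Rounding $\alpha$ up to the next element of $\mathcal A$ does not change $a(\alpha)$. Set $a(0)=a(\min\mathcal A)$.

For a *compression factor* $s\in(0,1]$, define
$$a(\alpha,s)=s\,a(\alpha)+(1-s)\,a(0).\tag{2.5}$$
Lemma 5 shows that every $a(\alpha)$ is a timetable. Timetables form a convex set, so $a(\alpha,s)$ is one as well.

The *backward rule* converts any timetable $a$ into a schedule. Put $b_j=a_j+p_j$, and relabel the jobs for this rule so that $b_1\le\dots\le b_n$. Set $C_n=b_n$. For $j=n-1,\dots,1$, let $\sigma_j$ be the $m$-th smallest of the start times $S_k=C_k-p_k$ with $k>j$, counted with multiplicity. If there are fewer than $m$ such jobs, let $\sigma_j=\infty$. Set
$$C_j=\min\{C_{j+1}-(b_{j+1}-b_j),\ \sigma_j\}.\tag{2.6}$$
Finally, translate all times by a common amount so that $C_1=b_1$.

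For example, let $m=2$ and let the timetable have intervals $[1,2)$, $[0,4)$, and $[0,4)$. The rule returns $[1,2)$, $[2,6)$, and $[2,6)$. The long jobs start first in the timetable, but they do not block the short job.

**Algorithm 1: Threshold Rounding with Backward List Scheduling**

*Input:* an instance and a finite set $\mathcal S\subset(0,1]$ of rational compression factors.

1. Solve the LP (2.1)–(2.3) and compute $\mathcal A$.
2. For each pair $(\alpha,s)\in\mathcal A\times\mathcal S$, apply the backward rule to $a(\alpha,s)$.
3. Return the cheapest schedule found.

## 3 Parameterised Analysis

We first show that the timetables $a(\alpha)$ respect the machine capacity on average. Next we bound each completion time of a single run in terms of its timetable alone. A weighted average over the runs then combines these two facts.

**Lemma 5.** *Every $a(\alpha)$ is a timetable, and every $a_j(\alpha)$ is nondecreasing in $\alpha$. Moreover,*
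$$\int_0^1V_{a(\alpha)}(t)\,d\alpha\le mt\quad\text{for all }t\ge0,\tag{3.1}$$
$$\int_0^1\sum_jw_j\big(a_j(\alpha)+p_j\big)\,d\alpha\le(1+\eta)^{n+1}\,\mathrm{OPT}_{\rm p}.\tag{3.2}$$

*Proof.* Monotonicity and $a_j(\alpha)\ge r_j$ follow from the definitions. For an arc $(i,j)$, constraint (2.2) at $t=q_j(\alpha)$ gives $q_i(\alpha)+\ell_{ij}\le(1+\eta)q_j(\alpha)$. Since $i\le j-1$,
$$a_j(\alpha)\ge(1+\eta)^{j-1}\big(q_i(\alpha)+\ell_{ij}\big)\ge a_i(\alpha)+\ell_{ij}.$$

The set of $\alpha$ with $q_j(\alpha)=\tau$ has measure $x_{j\tau}$, and $q_j(\alpha)\le a_j(\alpha)\le(1+\eta)^nq_j(\alpha)$. Hence (2.3) implies (3.1), and the left side of (3.2) is at most $(1+\eta)^n$ times the LP value. It remains to bound the LP value by $(1+\eta)\mathrm{OPT}_{\rm p}$.

Take a preemptive schedule with completion times $C_j^*$. Consider the times after $\max_jr_j$ at which no job runs and which lie in no interval $[C_i^*,C_i^*+d_{ij})$. Cutting out these times preserves feasibility and delays no job. We may therefore assume that $C_j^*\le H$ for all $j$.

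Put $a_j^*=C_j^*-p_j$. Job $j$ first starts no later than $a_j^*$, so $a^*$ is a timetable. At most $(C_k^*-t)_+$ units of job $k$ are processed after time $t$. Thus at least $\min\{p_k,(t-a_k^*)_+\}$ units are processed before $t$, which gives $V_{a^*}(t)\le mt$.

Round $a_j^*$ up to the nearest grid point $\tau_j$, and put the whole LP mass of $j$ there. Rounding up preserves the release dates and (2.3). We have $\tau_j\le(1+\eta)a_j^*+\eta$. Since $\ell_{ij}\ge1$ and $p_j\ge1$,
$$\tau_i+\ell_{ij}\le(1+\eta)(a_i^*+\ell_{ij})\le(1+\eta)\tau_j,\qquad \tau_j+p_j\le(1+\eta)C_j^*.$$
The first bound gives (2.2), and the second bounds the objective. ∎

The next lemma is the central step. A job that is still running at time $b_j$ in the timetable is charged to $j$ only for its part before $b_j$.

**Lemma 6.** *For every timetable $a$, the backward rule returns a schedule with*
$$C_j\le b_j+\frac{V_a(b_j)}m\qquad\text{for every job }j,\tag{3.3}$$
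*where $b_j=a_j+p_j$.*

*Proof.* Use the labelling of the rule, and take all times, including the $\sigma_j$, after the final translation. Put $\delta_j=C_j-b_j=S_j-a_j$. By (2.6),
$$0=\delta_1\le\delta_2\le\dots\le\delta_n,$$
and hence also $C_1\le\dots\le C_n$.

The release dates hold because $\delta_j\ge0$. For an arc $(i,j)$ we have $b_i<b_j$, so $\delta_i\le\delta_j$ and $S_j-S_i\ge a_j-a_i\ge\ell_{ij}$.

Now let $j$ be the job of smallest index running at some time $t$. Every other job $k$ running at $t$ has $k>j$ and $S_k\le t<C_j\le\sigma_j$. By the definition of $\sigma_j$, there are at most $m-1$ such jobs. Thus $S$ is a schedule.

Suppose that $\delta_i<\delta_{i+1}$. Then $C_i=\sigma_i$, so at least $m$ jobs $k>i$ start by time $C_i$. None of them finishes before $C_{i+1}$. All machines are therefore busy throughout $[C_i,C_{i+1})$, an interval of length at least $\delta_{i+1}-\delta_i$. These intervals are disjoint. Summing over $i<j$ gives
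$$m\delta_j\le V_S(C_j).$$

Finally, compare $V_S(C_j)$ with $V_a(b_j)$ term by term. A job $k\le j$ contributes $p_k$ to both. For $k>j$,
$$C_j-S_k=b_j-a_k+\delta_j-\delta_k\le b_j-a_k.$$
Hence $V_S(C_j)\le V_a(b_j)$, which proves (3.3). ∎

### 3.1 Averaging over Thresholds

Let $\mathrm{ALG}$ be the cost returned by Algorithm 1. Define
$$g_0=\sum_jw_j\big(a_j(0)+p_j\big),\qquad \gamma(\alpha)=\sum_jw_j\big(a_j(\alpha)-a_j(0)\big),\qquad \Gamma(\beta)=\int_0^\beta\gamma(\alpha)\,d\alpha.$$
All three are nonnegative, and the left side of (3.2) equals $g_0+\Gamma(1)$.

The work term in (3.3) can be large in a single run. Over all thresholds up to a level $\beta$, however, one application of (3.1) bounds its total.

**Lemma 7.** *For every $\beta\in(0,1]$ and $s\in\mathcal S$,*
$$\beta\cdot\mathrm{ALG}\le\Big(\beta+\frac1s\Big)g_0+s\,\Gamma(\beta)+\gamma(\beta).\tag{3.4}$$

*Proof.* By (2.5), $a_k(\alpha,s)\ge s\,a_k(\alpha)$. Since $s\le1$, this gives
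$$\big(t-a_k(\alpha,s)\big)_+\le\big(t/s-a_k(\alpha)\big)_+ ,$$
and so $V_{a(\alpha,s)}(t)\le V_{a(\alpha)}(t/s)$.

Put $b_j(\alpha)=a_j(\alpha,s)+p_j$, which is nondecreasing in $\alpha$. Let $C_j(\alpha)$ be the completion time of $j$ in the run $(\alpha,s)$. For $\alpha\le\beta$, Lemma 6 gives
$$C_j(\alpha)\le b_j(\alpha)+\frac1m\,V_{a(\alpha)}\big(b_j(\beta)/s\big).$$
The time $b_j(\beta)/s$ does not depend on $\alpha$, so (3.1) applies:
$$\int_0^\beta C_j(\alpha)\,d\alpha\le\int_0^\beta b_j(\alpha)\,d\alpha+\frac{b_j(\beta)}s.$$
Multiply by $w_j$ and sum over the jobs. Every run costs at least $\mathrm{ALG}$, and $\sum_jw_jb_j(\alpha)=g_0+s\gamma(\alpha)$. This yields (3.4). ∎

We now combine these inequalities over $\beta$. Fix $\beta_0\in[0,1)$ and a step function $s:[\beta_0,1]\to\mathcal S$. Define
$$\omega(\beta)=\exp\Big(-\int_\beta^1s(y)\,dy\Big),\qquad Z=\int_{\beta_0}^1\beta\,\omega(\beta)\,d\beta,\qquad Y=\int_{\beta_0}^1\frac{\omega(\beta)}{s(\beta)}\,d\beta.$$
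The function $\omega$ weights the work bounds, and $Z$ is the total weight that it induces on the schedules.

**Lemma 8.** *If $Z+Y\le1$, then $\mathrm{ALG}\le(1+\eta)^{n+1}\,\mathrm{OPT}_{\rm p}/Z$.*

*Proof.* Apply (3.4) with $s=s(\beta)$, multiply by $\omega(\beta)$, and integrate over $[\beta_0,1]$. The function $\omega\Gamma$ is continuous, and its derivative is $\omega\,(s\Gamma+\gamma)$ outside a finite set. Therefore
$$Z\cdot\mathrm{ALG}\le(Z+Y)g_0+\Gamma(1)-\omega(\beta_0)\Gamma(\beta_0)\le g_0+\Gamma(1).$$
Now apply (3.2). ∎

## 4 Choosing and Certifying the Parameters

The simplest choice is $\beta_0=0$ and $s\equiv1$. It gives $Z=1/e$ and $Y=1-1/e$, and hence the factor $e$ up to the grid error. Compressing the runs with large $\beta$ improves on this.

**Lemma 9.** *Let $\beta_0=3/20$. Let $s(\beta)=1$ for $\beta<4/5$ and $s(\beta)=5/6$ for $\beta\ge4/5$. Then $Z+Y<1$ and $Z>0.3726$.*

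*Proof.* Put $u=\omega(4/5)=e^{-1/6}$ and $v=\omega(3/20)=e^{-49/60}$. Where $s$ is constant, $\beta\omega$ has the antiderivative $(\beta/s-1/s^2)\omega$, and $\omega/s$ has the antiderivative $\omega/s^2$. Hence
$$Z=\frac{12u-6}{25}+\Big(\frac{17v}{20}-\frac u5\Big)=\frac{7u-6}{25}+\frac{17v}{20},\qquad Y=\frac{36}{25}(1-u)+(u-v),$$
and
$$Z+Y=\frac65-\frac{4u}{25}-\frac{3v}{20}.$$
For $z\ge0$, the Taylor polynomial of degree nine is a lower bound on $e^{-z}$. It gives $u>0.8464$ and $v>0.4419$. Substituting these values yields $Z>0.3726$ and $Z+Y<0.9983$. ∎

## 5 The Approximation Guarantee and Running Time

*Proof of Theorem 2.* Run Algorithm 1 with $\mathcal S=\{5/6,1\}$. The output is a schedule by Lemmas 5 and 6. Since $(1+\eta)^{n+1}\le e^{10^{-5}}<1.00002$, Lemmas 8 and 9 give
$$\mathrm{ALG}\le\frac{1.00002}{0.3726}\,\mathrm{OPT}_{\rm p}\le2.684\,\mathrm{OPT}_{\rm p}.$$

The grid has polynomially many points, each a rational number of polynomial bit length. The LP can therefore be solved exactly in polynomial time. There are at most $2n|\mathcal T|$ runs. Each run uses $O(n^2)$ comparisons, additions, and subtractions on numbers of polynomial bit length. ∎

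## Declaration of Generative AI Use

This paper, including its proofs, was produced by an AI system. It has not been refereed or formally verified.

## A Unit Processing Times

Assume that $p_j=1$ and $d_{ij}=0$ throughout. *Slot $t$* is the interval $[t,t+1)$. Rounding all start times down preserves feasibility, so we consider only integer start times.

Take an optimal schedule that also minimises $\sum_jS_j$. Each maximal sequence of consecutive nonempty slots begins at a release date, since otherwise a job in its first slot could start earlier. We may therefore restrict the time-indexed LP to the at most $n^2$ slots $r_k+i$ with $0\le i<n$. Its value is still at most $\mathrm{OPT}$.

Solve this LP and put
$$\mu_j=\sum_t t\,x_{jt},\qquad f_j=\min\{t:x_{jt}>0\}.$$
Then $r_j\le f_j\le\mu_j$. For an arc $(i,j)$, constraint (2.2) gives $q_j(\alpha)\ge q_i(\alpha)+1$ for all $\alpha$. Hence $f_j\ge f_i+1$ and $\mu_j\ge\mu_i+1$.

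The algorithm fills the slots in increasing order. A job is *available* in slot $t$ if it is released, has not started earlier, and all its predecessors have finished by time $t$. In each slot, start the $m$ available jobs with the smallest values $\mu_j$, or all of them if there are fewer. Empty slots are skipped, so the running time is polynomial. Let $S_j$ be the resulting start times.

Li [Li20] bounds the number of underused slots before a job by the depth of that job. The next lemma also constrains the jobs in the other slots.

**Lemma 10.** *For every job $j$ there are an integer $I$ with $0\le I\le\mu_j$ and a set $K$ of $m(S_j-I)$ jobs with the following property. Each $k\in K$ has a number $i_k\in[0,I]$ such that*
$$f_k\ge i_k\qquad\text{and}\qquad\mu_k\le i_k+\mu_j-I.$$

*Proof.* Set $\theta_{S_j}=\mu_j$ and consider $t=S_j-1,\dots,0$ in turn. If $m$ jobs $k$ with $\mu_k\le\theta_{t+1}$ start in slot $t$, call the slot *full* and set $\theta_t=\theta_{t+1}$. Otherwise call it *light* and set $\theta_t=\theta_{t+1}-1$. Let $\lambda_t$ count the light slots before time $t$, and put $I=\lambda_{S_j}$. Then $\theta_t=\mu_j-I+\lambda_t$.

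We prove by induction on $t\le S_j$ that, for every job $k$,
$$S_k\ge t\ \text{ and }\ \mu_k\le\theta_t\quad\Longrightarrow\quad f_k\ge\lambda_t.\tag{A.1}$$
This is clear for $t=0$. Suppose that $S_k\ge t+1$ and $\mu_k\le\theta_{t+1}$. If slot $t$ is full, then $\theta_t=\theta_{t+1}$ and $\lambda_t=\lambda_{t+1}$, so the induction hypothesis applies to $k$.

If slot $t$ is light, then $k$ was not available in it, since otherwise the algorithm would have started $m$ jobs with values at most $\mu_k$. One possibility is $r_k\ge t+1$, which gives $f_k\ge t+1\ge\lambda_{t+1}$. The other is that an immediate predecessor $k'$ has $S_{k'}\ge t$. Then $\mu_{k'}\le\mu_k-1\le\theta_t$, so
$$f_k\ge f_{k'}+1\ge\lambda_t+1=\lambda_{t+1}.$$

Applying (A.1) to $j$ at $t=S_j$ gives $I\le f_j\le\mu_j$. Let $K$ consist of the jobs in the $S_j-I$ full slots. For a job $k$ in full slot $t$, take $i_k=\lambda_t$. Then $\mu_k\le\theta_t=i_k+\mu_j-I$, and (A.1) gives $f_k\ge i_k$. ∎

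*Proof of Theorem 3.* Fix $j$, and take $I$ and $K$ from Lemma 10. Put
$$h=\mu_j-I+\tfrac12>0,\qquad \kappa=3-2\ln2,\qquad z=I+(1+\kappa)h.$$
For $k\in K$, choose slot $t$ with probability $x_{kt}$, and let $X_k$ be a uniform point of that slot. Then $X_k\ge i_k$ and $\mathbb E X_k\le i_k+h$. By (2.4), the densities of the $X_k$ sum to at most $m$ everywhere.

For $t\ge0$, define
$$\psi(t)=\frac{(z-t)_+}{z-h-\min\{t,I\}}.$$
The denominator is at least $\kappa h>0$. For $t\ge i_k$ we have $\psi(t)\ge(z-t)/(z-h-i_k)$, and hence $\mathbb E\,\psi(X_k)\ge1$. Summing over $K$ gives
$$S_j-I=\frac{|K|}m\le\int_0^\infty\psi(t)\,dt=I+h\ln\Big(1+\frac I{\kappa h}\Big)+\frac{(1+\kappa)^2}{2\kappa}\,h.$$
The tangent bound $\ln y\le y/2+\ln2-1$ now yields
$$S_j\le\Big(2+\frac1{2\kappa}\Big)I+\Big(\ln2+\frac12+\frac\kappa2+\frac1{2\kappa}\Big)h=\rho_1(I+h)=\rho_1\Big(\mu_j+\frac12\Big).$$
Since $\rho_1\ge2$, we obtain $C_j\le\rho_1(\mu_j+1)$. The LP value is $\sum_jw_j(\mu_j+1)\le\mathrm{OPT}$, and the theorem follows. ∎

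## B Proof of Theorem 4

Both parts use the following observation. Take a distribution over integer timetables with start times at most $H$. If the expected number of running jobs is always at most $m$, then its marginals are feasible for the time-indexed LP.

### B.1 Unit Jobs

A *layered graph* has $k$ layers of $N$ vertices each, with edges only between consecutive layers.

**The $k$-Partite Hypothesis [BN15].** *For all $\varepsilon,\delta>0$ and all integers $k,Q>1$, it is NP-hard to distinguish between the following two kinds of layered graphs.*

- ***Yes:*** *Each layer splits into classes $0,\dots,Q-1$ of at least $(1-\varepsilon)N/Q$ vertices each. Every edge from class $q$ of one layer to class $q'$ of the next has $q\le q'$.*
- ***No:*** *Any two sets of at least $\delta N$ vertices in consecutive layers are joined by an edge.*

The construction joins two known gadgets: a sequence of wide and thin layers, as in makespan lower bounds [Sve11, BN15], and a layer of work followed by a layer of weight [BK09]. Each gives ratio $2$ alone. We exceed $2$ by overloading the first gadget. In the Yes case, the excess work can be postponed until much of the weight has been completed.

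Fix an integer $R\ge3$ and set
$$Q=4R,\quad k=3R^2+2,\quad\varepsilon=\frac1{4R^2},\quad\delta=\frac1R,\quad M=4kR^2,\quad m=k(R+2)N.$$
Number the layers from $0$. Layers $0,\dots,3R^2-1$ form the *prefix*. The $R$ prefix layers whose index is divisible by $3R$ are *wide*, and the others are *thin*. After the prefix come a *bulk* layer and a thin *final* layer.

Replace each vertex by $M$ unit jobs in a wide layer, by $3RM$ unit jobs in the bulk layer, and by one unit job in a thin layer. For each edge, all jobs of the earlier vertex precede all jobs of the later one. Final jobs have weight $1$, and all other jobs have weight $0$. The constants in the $O(\cdot)$ terms below are absolute.

**Claim 1.** *In the No case, every schedule costs at least $(19R^2-O(R))N$.*

*Proof.* We may assume integer start times. Call a vertex unfinished while one of its jobs is unfinished. Let $T_i$ be the first time at which fewer than $\delta N$ vertices of layer $i$ are unfinished, and put $T_{-1}=0$.

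For $i\ge1$, at least $\delta N$ vertices of layer $i-1$ are unfinished at time $T_{i-1}-1$. Fewer than $\delta N$ vertices of layer $i$ have no neighbour among them. Only those vertices can have a job that starts before $T_{i-1}$. Thus, for every $i\ge0$, more than $(1-2\delta)N$ vertices of layer $i$ are processed entirely within $[T_{i-1},T_i]$.

It follows that $T_i-T_{i-1}$ is at least $1$, and also at least $(1-2\delta)/m$ times the number of jobs in layer $i$. Summing up to the bulk layer gives
$$T_{3R^2}\ge(3R^2-R)+(1-2\delta)\frac{4RMN}m=19R^2-O(R).$$
More than $(1-\delta)N$ final jobs start at or after this time. ∎

**Claim 2.** *In the Yes case, some schedule costs at most $(\tfrac{28}3R^2+O(R))N$.*

*Proof.* Every class has at most $(1+\varepsilon Q)N/Q=(1+1/R)N/Q$ vertices. The jobs of one class of a wide layer form a *block*. Split each class of the bulk layer into $3R$ blocks, each containing $M$ jobs per vertex. A block has at most $k(R+1)N$ jobs, and the thin layers have at most $kN$ jobs in total. It therefore suffices to place at most one block in each slot.

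Run class $q$ of prefix layer $i$ in slot $u_q+i$, where
$$u_q=\begin{cases}q,&0\le q<3R\quad\text{(early classes)},\\ 10R^2+q-3R,&3R\le q<4R\quad\text{(late classes)}.\end{cases}$$
The early wide blocks occupy each slot of $[0,3R^2)$ once. The late wide blocks occupy the first $R$ slots of each period of length $3R$ in $[10R^2,13R^2)$. The early classes finish the prefix by time $3R^2+3R$, and the late classes by time $13R^2+R$.

From time $3R^2+3R$ onwards, put the $12R^2$ bulk blocks into the slots that contain no wide block, in order of class. The $9R^2$ early bulk blocks end exactly at time $13R^2+3R$. Hence every class starts its bulk layer after finishing its prefix. Run each class of the final layer directly after its last bulk block.

Each class passes through the layers in order, and each layer finishes its classes in order. By the Yes property, all precedence constraints hold.

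The bulk blocks of one class span $O(R)$ slots. Its final jobs therefore finish within $O(R)$ of the mean position of these blocks. Up to shifts by $O(R)$, the bulk blocks have density $1$ on $[3R^2,10R^2]$, density $2/3$ on $[10R^2,13R^2]$, and density $1$ on $[13R^2,16R^2]$. Their mean position is
$$\frac{7\cdot6.5+2\cdot11.5+3\cdot14.5}{12}\,R^2+O(R)=\frac{28}3R^2+O(R).$$
The bound on the class sizes completes the proof. ∎

The ratio of the two bounds tends to $57/28$ as $R\to\infty$. For fixed $R$ the reduction is polynomial, which proves the conditional hardness.

For the integrality gap, let $N=1$ and let the layered graph be a path. This is a No instance, so Claim 1 applies. Choose $q\in\{0,\dots,Q-1\}$ uniformly, and run every layer in the slots that Claim 2 assigns to class $q$, with $M$ bulk jobs per slot. Each slot holds a block for at most one value of $q$, so its expected load is at most $M/Q+k\le m$. The expected cost is $\tfrac{28}3R^2+O(R)$. This proves part (a). ∎

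### B.2 Precedence Delays

For the upper bound, start from an optimal solution of the time-indexed LP. Integrating (2.4) gives (2.3). Section 3 therefore applies with $\eta=0$ and with the LP value on the right side of (3.2). By Lemma 9, the gap is at most $1/Z<2.684$.

For the lower bound, let $m=1$, $c=(\sqrt5-1)/2$, and $L=\lfloor cR^2\rfloor$ for a large integer $R$. There are $R$ *long* jobs of length $R^2$ and weight $0$. All of them precede a unit job $j^*$ of weight $R^2$. There is also a separate chain of $L$ unit jobs of weight $1$, with delay $R-1$ on each of its arcs. All other delays and all release dates are zero.

Start the chain at a uniform time in $\{0,\dots,R-1\}$, and run one of its jobs every $R$ time units. Start all long jobs together at a uniform time in $\{0,R^2,\dots,(R+2)R^2\}$, and run $j^*$ directly after them. The expected load is at most
$$\frac1R+\frac{R+1}{R+3}\le1.$$
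Hence the LP value is at most $\tfrac12(1+c^2)R^5+O(R^4)$.

Now take any schedule, and let $y$ chain jobs run before $j^*$. Consecutive chain jobs start at least $R$ apart. If $b\ge1$ long jobs run between them, they start at least $bR^2\ge R+b(R^2-R)$ apart. All long jobs run before $j^*$, so
$$C_{j^*}\ge(y-1)R+R^3-R^2.$$
For the same reason, the $i$-th chain job finishes no earlier than $(i-1)R$, and no earlier than $(i-1)R+R^3-R^2$ if $i>y$. The cost is therefore at least
$$R^2(yR+R^3)+(L-y)R^3+\tfrac12L^2R-O(R^4)=\Big(1+c+\frac{c^2}2\Big)R^5-O(R^4).$$
Letting $R\to\infty$ shows that the integrality gap is at least
$$\frac{2+2c+c^2}{1+c^2}=\frac{3+\sqrt5}2 .$$
This proves part (b). ∎
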